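\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\def\FF{\mathbb F}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\let\eps=\varepsilon
\let\phi=\varphi
\DeclareMathOperator{\ord}{ord}
\setlist[enumerate]{label=\upshape(\roman*)}

\begin{document}
\title{Large sum-avoiding sets in finite vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set $B\subseteq A$ is sum-avoiding in $A$ if no two distinct elements of $B$ have their sum in $A$. Suppose that $A\subseteq\FF_p^n$ has no sum-avoiding subset with more than $k$ elements. We prove that $A$ agrees with an affine subspace up to a factor quasi-polynomial in $k$, provided that the order of $2$ modulo $p$ is at least $C_\eps k^{1+\eps}$. When this order is at most $k/2$, there are examples of a different kind.

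This yields lower bounds for the Erd\H{o}s--Moser problem in all fields of odd prime order. As a limiting case, every set of $N$ integers has a sum-avoiding subset of size $\Omega(\exp((\log N)^c))$, a bound of the same shape as Ruzsa's upper bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite subset of an abelian group. A set $B\subseteq A$ is called \emph{sum-avoiding} in $A$, or sum-free with respect to $A$, if $b+b'\notin A$ for all distinct $b,b'\in B$. We write $\phi(A)$ for the largest size of such a set. Erd\H{o}s and Moser~\cite{E65} asked how small $\phi(A)$ can be when $A$ consists of $N$ numbers. Choi~\cite{Choi} gave a logarithmic lower bound, and Sudakov, Szemer\'edi, and Vu~\cite{SSV} gave the first superlogarithmic one. After improvements by Dousse~\cite{Dousse} and Shao~\cite{Shao}, Sanders~\cite{San21} reached $(\log N)^{1+c}$; another proof is due to Beker~\cite{Beker}. In the other direction, Ruzsa~\cite{Ruzsa} found sets with $\phi(A)\le\exp(O(\sqrt{\log N}))$.

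The finite vector spaces $\FF_p^n$ are the groups in which large sum-free sets are best understood (see Reiher and Zotova~\cite{RZ} and the references there). For sum-avoiding sets they are harder than the integers: they contain copies of all small sets of integers, and in addition every subspace $H$ has $\phi(H)=1$. The following result from~\cite{TV16} describes the situation qualitatively.

\begin{theorem}[Tao and Vu]\label{thm:TV}
For every $k$ there is a number $C(k)$ with the following property. If a finite subset $A$ of an abelian group satisfies $\phi(A)\le k$, then all but at most $C(k)$ of its elements are covered by at most $k$ finite subgroups, in each of which $A$ has density at least $1/C(k)$.
\end{theorem}

Their proof gives no bound on $C(k)$. In view of Ruzsa's construction, the best one can hope for in a statement of this kind is a bound of the form $\exp((\log k)^{O(1)})$. There is also an arithmetic obstruction. Let $\ord_p(2)$ denote the multiplicative order of $2$ modulo an odd prime $p$.

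\begin{example}\label{ex}
Put $\tau=\ord_p(2)$ and $A=\{2^tx\colon 0\le t<\tau,\ 1\le x\le\sqrt p\}\subseteq\FF_p$. Among any $2\tau+1$ elements of $A$ there are two of the form $2^tx$, $2^tx'$ with $x\equiv x'\pmod 2$. Their sum $2^{t+1}\frac{x+x'}2$ lies in $A$. Thus $\phi(A)\le 2\tau$, although $\lfloor\sqrt p\rfloor\le |A|\le\tau\sqrt p$.
\end{example}

Our main result gives a quasi-polynomial bound as soon as the order of $2$ is slightly too large for this example.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C$ such that the following holds for all $k\ge3$, all $n\ge1$, and all odd primes $p$ with $\ord_p(2)\ge Ck^{1+\eps}$. If $A\subseteq\FF_p^n$ is nonempty and $\phi(A)\le k$, then some affine subspace $U$ satisfies
\[
|A\cap U|\ge\exp\bigl(-C(\log k)^C\bigr)\max\{|A|,|U|\}\,.
\]
\end{theorem}

For $n=1$ the subspace is a point or the whole field, and we obtain the following.

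\begin{cor}\label{cor:p}
For every $\eps>0$ there is some $c>0$ such that for every odd prime $p$ and every nonempty $A\subseteq\FF_p$ we have
\[
\phi(A)\ge c\min\bigl\{\ord_p(2)^{1-\eps},\ \exp((\log\mu)^c)\bigr\}\,,
\quad\text{where }\ \mu=\min\{|A|,p/|A|\}\,.
\]
\end{cor}

By Example~\ref{ex}, the first term is sharp up to the $\eps$ for primes with $\ord_p(2)\le\exp((\log p)^{o(1)})$, such as Mersenne primes. (Whether there are infinitely many such primes is open.) By Ruzsa's construction, the second term is sharp up to the value of $c$.

A finite subset $A$ of a torsion-free abelian group can be mapped to $\FF_p$, for every large $p$, by a homomorphism on $\langle A\rangle$ that is injective on $A\cup(A+A)$. As $\ord_p(2)\ge\log_2p$, letting $p$ tend to infinity leads back to the original problem.

\begin{cor}\label{cor:Z}
There is a constant $c>0$ such that every nonempty finite subset $A$ of a torsion-free abelian group satisfies $\phi(A)\ge c\exp((\log|A|)^c)$.
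\end{cor}

To prove Theorem~\ref{thm:main} we start with a progression in which $A$ is dense and follow $A$ through its dilates by $2,4,8,\dots$. Tur\'an's theorem allows the density to drop by a factor depending on $k$ at every step. In \S\ref{sec:mid} and \S\ref{sec:time} we show that these losses do not accumulate: after $k^6$ steps the density is still quasi-polynomial in $1/k$. In \S\ref{sec:order} we deduce that many powers of $2$ behave like algebraic numbers of small height, which bounds the order of $2$.

\begin{rem}
The passage to midpoints goes back to~\cite{SSV} and is also used in~\cite{San21,Beker}. The alternative between growth and structure in Lemma~\ref{lem:alt} is modelled on the flattening argument of Bourgain and Gamburd~\cite{BG}. The folding step in its proof is the usual way of making a progression proper (cf.~\cite[Chapter~3]{TV}).
\end{rem}

\subsection*{Notation}
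Logarithms are natural and implied constants are absolute. We write $\xi\cdot X=\{\xi x\colon x\in X\}$. The number of solutions of $x+y=x'+y'$ with $x,x'\in X$ and $y,y'\in Y$ is denoted by $E(X,Y)$. Edges of graphs are counted as ordered pairs.

\section{Preliminaries}

We begin with two forms of Tur\'an's theorem.

\begin{lemma}\label{lem:turan}
Consider a graph without independent sets of size $k+1$.
\begin{enumerate}
\item Any $n$ vertices span at least $n^2/k-n$ edges.
\item If $X_0,\dots,X_k$ are sets of at least $(k+1)^2$ vertices each, then for some $i<j$ at least $|X_i||X_j|/(k+1)^2$ pairs in $X_i\times X_j$ are edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Tur\'an's theorem. For (ii), pick a random vertex from each $X_i$. With probability at least $1/2$ these vertices are distinct, and then they span an edge.
\end{proof}

A \emph{proper coset progression} of rank $d$ is a set $H+\{\sum_{i\le d}n_iv_i\colon |n_i|\le N_i\}$, where $H$ is a finite subgroup and the sums are distinct modulo $H$.

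\begin{theorem}[Balog--Szemer\'edi--Gowers, Sanders]\label{thm:San}
Let $X$ be a nonempty finite subset of an abelian group with $E(X,X)\ge e^{-y}|X|^3$, where $y\ge2$. Then there are a proper coset progression $M$ of rank $O(y^6)$ and a point $x$ such that
\[
|X\cap(x+M)|\ge\exp(-O(y^6\log y))\max\{|X|,|M|\}\,.
\]
\end{theorem}

\begin{proof}
The Balog--Szemer\'edi--Gowers theorem~\cite[\S2.5]{TV} provides $X'\subseteq X$ with $|X'|\ge e^{-O(y)}|X|$ and $|X'+X'|\le e^{O(y)}|X'|$. By~\cite[Theorem~1.1]{San12}, the set $X'+X'-X'-X'$ contains such an $M$ with $|M|\ge\exp(-O(y^6\log y))|X'|$. Pl\"unnecke's inequality gives $|X'+M|\le e^{O(y)}|X'|$. So by averaging, some translate of $M$ contains $e^{-O(y)}|M|$ points of $X'$.
\end{proof}

The next two results, taken from~\cite[Theorem~C]{Bou} and~\cite{BM}, are needed only in \S\ref{sec:order}. We write $\mathcal M(f)$ for the Mahler measure of a polynomial $f$.

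\begin{theorem}[Bourgain]\label{thm:Bou}
There is an absolute constant $c_0>0$ such that all nonempty $X\subseteq\FF_p$ and $B\subseteq\FF_p^\times$ with $|B|\le\min\{|X|,p/|X|\}$ satisfy
\[
\sum_{b\in B}E(X,b\cdot X)=O(|B|^{1-c_0}|X|^3)\,.
\]
\end{theorem}

\begin{theorem}[Blanksby and Montgomery]\label{thm:BM}
A monic irreducible integer polynomial $f$ of degree $\nu$ with $f(0)\ne0$ and $\mathcal M(f)\le1+1/(52\nu\log6\nu)$ is cyclotomic.
\end{theorem}

By a \emph{lattice} we mean a free abelian group of finite rank.

\begin{dfn}
A \emph{progression} in an abelian group $G$ is a set $V=\psi(K\cap\Gamma)$. Here $\Gamma$ is a lattice, $K\subseteq\Gamma\otimes\RR$ is the closed unit ball of a norm, and $\psi\colon\Gamma\to G$ is a homomorphism; these data are regarded as part of $V$. The \emph{rank} of $V$ is the rank of $\Gamma$, and its \emph{nullity} is the rank of $\ker\psi$. We call $V$ \emph{proper} if $\psi$ is injective on $K\cap\Gamma$. For $\lambda>0$ we put $\lambda V=\psi(\lambda K\cap\Gamma)$.
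\end{dfn}

Let $V$ have rank at most $d$. A maximal subset of $(z+\lambda K)\cap\Gamma$ with mutual distances greater than $1$ has at most $(2\lambda+1)^d$ points, by comparison of volumes. So for every $z\in\Gamma\otimes\RR$,
\begin{equation}\label{eq:cover}
\psi\bigl((z+\lambda K)\cap\Gamma\bigr)\text{ is covered by $(2\lambda+1)^d$ translates of $V$.}
\end{equation}

Using the product and the fibre product of the lattices, we regard the sum $U+V$ and the intersection $U\cap V$ of two progressions as progressions. Their ranks are at most the sum of the ranks of $U$ and $V$. If $U$ and $V$ are proper, then so is $U\cap V$, and its nullity is the sum of their nullities. Moreover,
\begin{equation}\label{eq:inter}
(x+U)\cap(y+V)\text{ lies in a translate of }2(U\cap V)\,.
\end{equation}

For a nonempty finite set $X$ and a progression $V$ we put
\[
[X:V]=\log\frac{|X|}{\max_x|X\cap(x+V)|}\,.
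\]

\begin{lemma}\label{lem:rules}
Let $U$, $V$, $Z$ be progressions of rank at most $d$, and let $Y\subseteq X$ be nonempty finite sets.
\begin{enumerate}
\item $[X:V]\le[Y:V]+\log(|X|/|Y|)$.
\item Both $\log(|U|/|U\cap V|)$ and $\log(|U+V|/|V|)$ equal $[U:V]+O(d)$, and $U$ is covered by $e^{[U:V]+O(d)}$ translates of $V$.
\item $[X:V]\le[X:U]+[U:V]+O(d)$.
\item $[U+V:Z]+[U\cap V:Z]\le[U:Z]+[V:Z]+O(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is obvious. The first formula in (ii) follows from \eqref{eq:cover} and \eqref{eq:inter}. A maximal family of disjoint sets $u+(U\cap V)$ with $u\in U$ has at most $|2U|/|U\cap V|$ members, and the corresponding sets $u+2(U\cap V)$ cover $U$. This gives the covering and hence the upper bound on $|U+V|$. The lower bound holds because every sum has at most $e^{O(d)}|U\cap V|$ representations. The covering also implies (iii). Finally, (ii) applied to $U+Z$ and $V+Z$ yields
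\[
|U+V+Z|\,|(U\cap V)+Z|\le e^{O(d)}|U+Z|\,|V+Z|\,,
\]
which is (iv).
\end{proof}

\section{Midpoint systems}\label{sec:mid}

From now on $k$ is a sufficiently large integer, $L=\lceil10\log k\rceil$, and
\[
r=L^8,\qquad D=L^{26},\qquad a=L^{600},\qquad m=L^{603},\qquad s=L^{607}.
\]

\begin{dfn}
A \emph{frame} in a lattice $\Lambda$ is a progression of the form $W=K\cap\Lambda$. A \emph{system} on $W$ is a sequence $(S_t)_{t\ge0}$ of subsets of $W$ such that, among any $k+1$ points of $S_t$ that are congruent modulo $2\Lambda$, some two have their midpoint in $S_{t+1}$.

A \emph{piece at time $t$} is a proper progression $V\subseteq W$ of nullity at most $r$ such that $|S_t\cap(x+V)|\ge e^{-a}|V|$ for some $x$.
\end{dfn}

The rank of a piece exceeds that of $W$ by at most $r$. This will later allow us to nest many pieces inside each other. The aim of this section is to turn an arbitrary large set into a piece at a slightly later time.

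\begin{prop}\label{prop:piece}
Let $(S_t)$ be a system on a frame $W$ of rank at most $D$. If $X\subseteq S_t$ satisfies $|X|\ge\max\{e^{-10s}|W|,e^a\}$, then at some time in $[t,t+11s]$ there is a piece $V$ with $[X:V]\le m/L$.
\end{prop}

To reduce the nullity we use the fact that a dense set in $r$ dimensions grows by a factor of almost $2^r$ when midpoints are taken.

\begin{lemma}\label{lem:grow}
Put $b=2L^{399}$. Let $u_1,\dots,u_r$ be vectors in a lattice $\Gamma$ that are linearly independent modulo $2\Gamma$, and let $\Gamma_u$ be the group they generate. Let $Y\subseteq\Gamma$ be a nonempty finite set with
\[
\Bigl|Y+\Bigl\{\sum n_iu_i\colon|n_i|\le r^{2b+2}\Bigr\}\Bigr|\le e^b|Y|\,.
\]
Consider a graph on $Y$ whose edges lie within cosets of $\Gamma_u$, such that any $k+1$ points in a common coset span an edge. Then the edges $(y,y')$ have at least $2^re^{-L}|Y|$ distinct sums $y+y'$.
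\end{lemma}

\begin{proof}
By the independence modulo $2\Gamma$, edges in different cosets have different sums. Identify each coset with $\ZZ^r$ and divide it into grid cubes of side $r^{2i}$, called $i$-cells. Let $\rho_i(y)$ be the density of $Y$ in the $i$-cell of $y\in Y$, so that $\rho_0(y)=1$.

The $(b+1)$-cells meeting $Y$ have total size at most $e^b|Y|$. Hence at least half of all $y\in Y$ satisfy $\rho_{b+1}(y)\ge e^{-b-1}$, and for each of them there is some $i\le b$ with $\rho_{i+1}(y)\ge\rho_i(y)/e$. By the box principle there are $i$, $\beta$, and $Y'\subseteq Y$ with $|Y'|\ge L^{-O(1)}|Y|$ such that $\rho_i\le\beta$ and $\rho_{i+1}\ge\beta/e^2$ on $Y'$. Put $\ell=r^{2i}$ and $h=r\ell$. Since $\beta\ell^r\ge1$, we have $\beta h^r\ge r^r$.

Now consider all cubes of side $h$, in arbitrary position. The $(i+1)$-cells meeting $Y'$ have total size at most $e^2|Y|/\beta$. So at most $(1+1/r)^re^2|Y|/\beta\le e^3|Y|/\beta$ of the cubes meet $Y'$. By Lemma~\ref{lem:turan}(i) and the Cauchy--Schwarz inequality, the number of edges within $Y'$, summed over all cubes, is at least
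\begin{equation}\label{eq:edges}
\frac{\beta|Y'|^2h^{2r}}{e^3k|Y|}-|Y'|h^r\ge\frac{\beta|Y'|^2h^{2r}}{2e^3k|Y|}\,.
\end{equation}

A pair $(y,y')$ lies in $\prod_j(h-|y_j-y'_j|)_+$ cubes. Since $Y'$ has density at most $\beta$ in every $i$-cell, the pairs with a given sum $z$ contribute at most
\[
\beta\sum_{y\in\ZZ^r}\prod_{j=1}^r(h+2\ell-|2y_j-z_j|)_+
\le\beta\,2^{-r}(h+3\ell)^{2r}\le e^6\beta\,2^{-r}h^{2r}.
\]
Comparing this with \eqref{eq:edges}, we find at least $2^r|Y'|^2/(2e^9k|Y|)\ge2^re^{-L}|Y|$ sums.
\end{proof}

\begin{lemma}\label{lem:alt}
Let $(S_t)$ be a system on a frame $W\subseteq\Lambda$ of rank at most $D$, and let $X\subseteq S_t$ satisfy $|X|\ge e^a$. Then one of the following holds.
\begin{enumerate}
\item There are $t'>t$ and $X'\subseteq S_{t'}$ such that $\gamma=\log(|X'|/|X|)$ is at least $t'-t$, and $[X:V]\le[X':V]+\gamma/L^6$ for all progressions $V$ of rank at most $2D$.
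\item At some time in $[t,t+s]$ there is a piece $V$ with $[X:V]\le a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_0$ be a largest part of $X$ lying in one class modulo $2\Lambda$. Join two of its points if their midpoint is in $S_{t+1}$. There are at least $|X_0|^2/2k$ edges. Let $\rho(z)$ be the number of edges with midpoint $z$.

\smallskip
\emph{First Case: At least half of the edges have a midpoint $z$ with $\rho(z)\le e^{-L^{33}}|X_0|$.}
\smallskip

For some integer $i\ge L^{33}$, at least $|X_0|^2/(4ki^2)$ edges have their midpoint in
\[
X'=\{z\colon e^{-i-1}|X_0|<\rho(z)\le e^{-i}|X_0|\}\,.
\]
Thus $|X'|\ge e^i|X_0|/(4ki^2)\ge e^{i/2}|X|$. Suppose that $x+V$ contains $e^{-\kappa}|X'|$ points of $X'$. Then some $y\in X_0$ has at least $e^{-\kappa-1}|X_0|/(4ki^2)$ neighbours in $2x-y+2V$. So \eqref{eq:cover} gives $[X:V]\le\kappa+O(D+\log i)\le\kappa+i/(2L^6)$, and (i) holds with $t'=t+1$.

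\smallskip
\emph{Second Case: Otherwise.}
\smallskip

Now $E(X_0,X_0)\ge e^{-L^{33}}|X_0|^3/4k$. Put $d=L^{199}$. Theorem~\ref{thm:San} yields a proper progression $V_0$ of rank at most $d$ and a set $Y_0=X\cap(x+V_0)$ with $|Y_0|\ge e^{-d}\max\{|X|,|V_0|\}$. We attempt to construct progressions $V_0\subseteq V_1\subseteq\dots\subseteq V_{d^2}$ of rank at most $d$ and sets $Y_j\subseteq S_{t+j}\cap(x+V_j)$ with
\[
|Y_j|\ge(2^re^{-L})^j|Y_0|\,.
\]
Two operations will be applied to the current progression $V=\psi(K\cap\Gamma)$.

\emph{Folding.} If $\ker\psi$ contains a primitive vector $w$ of norm at most $4$, we replace $\Gamma$ and $K$ by their projections along $w$. The rank drops. The new progression lies between $V$ and $3V$, so the size grows by a factor of at most $7^d$.

\emph{Refining.} Suppose that no folding is possible and that $w_1,\dots,w_r\in\ker\psi$ are independent modulo $2\Gamma$. We adjoin the vectors $w_i/2$ to $\Gamma$ and map them to $0$. The new progression is proper, since a kernel vector of norm at most $2$ would double to one in $\Gamma$ of norm at most $4$. By \eqref{eq:cover}, any $i$ consecutive refinements multiply the size by at most $3^d2^{ri}$.

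In each step we fold as often as possible and then refine once. There are at most $d$ foldings altogether. So at any moment after $j$ refinements the current progression satisfies
\begin{equation}\label{eq:dense}
|V|\le e^{O(d^2)}2^{rj}|V_0|\le5^{-d}e^b|Y_j|\,,\qquad\text{where } b=2Ld^2.
\end{equation}

Suppose that $V_j$ and $Y_j$ are given, $j<d^2$, and let $V=\psi(K\cap\Gamma)$ arise from $V_j$ by folding as often as possible. Let $\Gamma_1$ consist of the lattice points in the real span of the vectors in $\Gamma$ of norm at most $\zeta=1/(dr^{2b+3})$.

Assume first that $\Gamma_1\cap\ker\psi$ has rank at least $r$. As this is a primitive sublattice, it contains vectors $w_1,\dots,w_r$ that are independent modulo $2\Gamma$. We use them to refine $V$ to $V_{j+1}$. Subtracting even multiples of short spanning vectors, we find $u_i\in w_i+2\Gamma$ of norm at most $d\zeta$. Then $\psi(u_i)\in2\Lambda$, and $u_i/2$ belongs to the refined lattice. Regard $Y_j$ as a subset of $K\cap\Gamma$, and join two points in a common coset of $\Gamma_u$ if the midpoint of the corresponding points of $S_{t+j}$ lies in $S_{t+j+1}$. The sumset in Lemma~\ref{lem:grow} is contained in $2K\cap\Gamma$, so by \eqref{eq:dense} the lemma applies. Since $V_{j+1}$ is proper, the midpoints of the edges form a set $Y_{j+1}$ as required.

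If $\Gamma_1\cap\ker\psi$ has rank less than $r$, then $V'=\psi(K\cap\Gamma_1)\cap W$ is proper and has nullity less than $r$. By \eqref{eq:cover}, $V$ is covered by $(2/\zeta+1)^d\le e^{a/4}$ translates of $\psi(K\cap\Gamma_1)$. So by \eqref{eq:inter}, each of $Y_0$ and $Y_j$ is covered by $e^{a/2}$ translates of $V'$. Together with \eqref{eq:dense} this shows that $V'$ is a piece at time $t+j$ with $[X:V']\le a$, and (ii) holds.

It remains to treat the case that the construction reaches $X'=Y_{d^2}$. Then $\gamma\ge rd^2/2$. For every progression $V$ of rank at most $2D$, Lemma~\ref{lem:rules} and \eqref{eq:dense} give
\[
[X:V]\le[V_{d^2}:V]+O(d)\le[X':V]+b+O(d)\le[X':V]+\gamma/L^6.
\]
So (i) holds with $t'=t+d^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:piece}]
Apply Lemma~\ref{lem:alt} repeatedly. The numbers $\gamma$ are at least $1$ and sum to at most $10s$, so (ii) occurs after at most $10s$ units of time. The resulting piece $V$ has rank at most $D+r\le2D$. Hence $[X:V]\le a+10s/L^6\le m/L$.
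\end{proof}

\section{Doubling the time}\label{sec:time}

This section proves that a system on a large frame cannot die out quickly.

\begin{theorem}\label{thm:persist}
Let $(S_t)$ be a system on a frame $W$ of rank at most $L^{22}$. Suppose that $|W|\ge\exp(L^{624})$ and $|S_0|\ge e^{-a}|W|$. Then for every integer $T\in[1,2^L]$ there is some $t\in[T,T+L^{609}]$ with $|S_t|\ge e^{-2s}|W|$.
\end{theorem}

We argue by induction on $\log T$. Running the system twice for time $T/2$ doubles the codimension of the resulting piece. To recover, we produce many such pieces in nearly general position; the midpoints between two of them then fill a much larger progression. General position must therefore be part of the induction hypothesis.

All progressions in this section have rank at most $D$. For progressions $U\subseteq W$ and $Z$ we put
\[
c_W(U)=\log\frac{|W|}{|U|}\qquad\text{and}\qquad
g_W(Z,U)=\log\frac{|U\cap Z|\,|W|}{|U|\,|W\cap Z|}\,.
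\]
For subspaces of a finite vector space, these numbers would be proportional to the codimension of $U$ and to the number of independent equations that $U$ shares with $Z$. Clearly $g_W(Z,U)\le c_W(U)$. By Lemma~\ref{lem:rules} we have $g_W(Z,U)=[W:Z]-[U:Z]+O(D)$, and hence
\begin{equation}\label{eq:mono}
-O(D)\le g_W(Z,U)\le g_W(Z,V)+[V:U]+O(D)\qquad\text{for }U,V\subseteq W.
\end{equation}

\begin{lemma}\label{lem:chain}
For progressions $U,F\subseteq W$ and $U^+=(U+F)\cap W$ we have
\begin{enumerate}
\item $c_W(U)=c_W(U^+)+c_F(U\cap F)+O(D)$ and $c_W(U^+)=g_W(F,U)+O(D)$,
\item $g_W(Z,U)\le g_W(Z,U^+)+g_F(Z,U\cap F)+O(D)$,
\item $g_W(Z,U)\le g_W(F,U)+g_F(Z,U\cap F)+O(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $U+F\subseteq2W$, we have $|U+F|=e^{O(D)}|U^+|$ and $[U^+:Z]=[U+F:Z]+O(D)$. So (i) and (ii) follow from Lemma~\ref{lem:rules}(ii) and (iv). Together they imply (iii).
\end{proof}

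Put $\eta=L^{-2}$ and $\theta=\eta/m$. A \emph{test family} is a finite family of progressions $Z$ with weights $w_Z\ge0$, whose sum we denote by $|w|$. We write
\[
\Sigma_W(U,y)=\sum_{Z\colon g_W(Z,U)>y}w_Z\,e^{\theta g_W(Z,U)}.
\]
Finally, let $\delta_\ell=\ell L^{-8}/m$ and $\Delta_\ell=30(\ell+1)s$. Note that $\delta_\ell s\le L^{-3}$ for $\ell\le L$.

\begin{prop}\label{prop:ind}
Let $0\le\ell\le L$ and $\lambda=L-\ell+1$. Suppose that
\begin{enumerate}[label=\upshape(\alph*)]
\item $W$ is a frame of rank at most $2\lambda L^{22}$ with $|W|\ge\exp((\ell+1)L^{622})$,
\item $(S_t)$ is a system on $W$, and $t$ is a time with $|S_t|\ge e^{-\lambda a}|W|$,
\item every member $Z$ of a given test family has rank at most $\lambda L^{24}$ and satisfies $c_W(W\cap Z)\le3s+\lambda m$.
\end{enumerate}
Then for every integer $T\in[1,2^\ell]$ there is a piece $V$ at some time in $[t+T,t+T+\Delta_\ell]$ such that $c_W(V)\le s$ and
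\[
\Sigma_W(U,m)\le\delta_\ell\,c_W(U)\,|w|
\]
for all progressions $U$ of rank at most $\lambda L^{24}$ with $V\subseteq U\subseteq W$.
\end{prop}

Theorem~\ref{thm:persist} is the case $\ell=L$. It is essential that the bound is linear in $c_W(U)$. When two runs are concatenated, $c_W(U)$ splits into two parts, and so $\delta_\ell$ does not double.

\begin{proof}
Let $\ell=0$. By Lemma~\ref{lem:turan}(i), applied to one class modulo $2\Lambda$, we have $|S_{t+1}|\ge|S_t|/(2^{D+1}k)$. So Proposition~\ref{prop:piece} gives a piece $V$ with $c_W(V)\le m/L+O(La)\le m$. For $U\supseteq V$ the sum $\Sigma_W(U,m)$ is then empty.

Now let $\ell\ge1$ and write $\delta=\delta_{\ell-1}$. We shall apply the induction hypothesis inside proper progressions, as follows. If $F=\psi(K'\cap\Gamma)$ is proper and $y$ is a point, then the sets
\[
\{\gamma\in K'\cap\Gamma\colon y+\psi(\gamma)\in S_t\}
\]
form a system on the frame $K'\cap\Gamma$. We identify this frame with $F$ and speak of the \emph{restriction} to $y+F$. A progression $Z$ is replaced by $Z\cap F$, which is a progression in $\Gamma$; this does not change the numbers $g_F(Z,\cdot)$.

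All frames and pieces below have rank at most $4L^{23}$. Each progression passed to the induction hypothesis arises from one of rank at most $\lambda L^{24}$ by a bounded number of sums and intersections with them. So its rank is at most $(\lambda+1)L^{24}$, as required. By \eqref{eq:mono} we have $c_F(F\cap Z)\le c_W(W\cap Z)+O(D)$ for $F\subseteq W$, so (c) is inherited.

Write $W=K\cap\Lambda$, and consider the frame $W_0=K\cap2\Lambda$ in the lattice $\Lambda_0=2\Lambda$. By \eqref{eq:cover} we have $c_W(W_0)=O(D)$. So we can choose $x_0$ such that the restriction $(S^0_t)$ of our system to $x_0+W_0$ satisfies $|S^0_t|\ge e^{-O(D)}|S_t|$ at the given time $t$.

By an \emph{outcome} we mean a piece of $(S^0_t)$ at a time in $[t+T,t+T+\Delta_{\ell-1}+11s]$. A progression $U\subseteq W$ \emph{captures} an outcome $V$ if its rank is at most $\lambda L^{24}$ and $[V:U]\le m/2$.

\begin{claim}\label{clm:A}
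Let a test family satisfy {\upshape(c)}. Let $F\subseteq W_0$ be a proper progression in $\Lambda_0$ of nullity at most $L^{22}$ with $c_W(F)\le3L^{14}s$. Then there is an outcome $V$ with
\[
g_W(F,V)\le2m/L\qquad\text{and}\qquad c_F(V\cap F)\le2s+2m/L
\]
such that every $U$ capturing $V$ satisfies
\[
\Sigma_F(U\cap F,4m)\le(1+O(\eta))\,\delta\,c_F(U\cap F)\,|w|\,.
\]
\end{claim}

\begin{proof}
We have $\sum_{y\in\Lambda_0}|S^0_t\cap(y+F)|=|S^0_t||F|$, and at most $5^D|W|$ terms are nonzero. Hence at least $|S^0_t|/2$ terms are at least $e^{-(\lambda+1)a}|F|$. From the corresponding points we greedily select a set $Y$ such that the \emph{fibres} $y+F$ with $y\in Y$ are disjoint and
\begin{equation}\label{eq:fibres}
|Y|\ge e^{-O(La)}|W|/|F|\,.
\end{equation}

Fix $y\in Y$ and restrict $(S^0_t)$ to $y+F$. The induction hypothesis, with $\lceil T/2\rceil$ in place of $T$, gives a piece $V_1\subseteq F$ at a time $t_1$. The weights $w'_Z=w_Ze^{\theta g_F(Z,V_1)}$ satisfy
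\[
|w'|\le e^\eta|w|+\Sigma_F(V_1,m)\le(1+O(\eta))|w|\,.
\]
If $t_1\ge t+T$, put $V_y=V_1$. Otherwise restrict further to a translate of $V_1$ in which the density at time $t_1$ is at least $e^{-a}$. Apply the induction hypothesis there, with the weights $w'$ and the duration $t+T-t_1$, to get a piece $V_y\subseteq V_1$. Condition (a) holds in both applications, because the rank has grown by at most $L^{22}+r$ and $c_W(V_1)\le L^{622}$.

In either case $c_F(V_y)\le2s$. Moreover, at some time $t_y\in[t+T,t+T+\Delta_{\ell-1}]$ there is a set $X_y\subseteq S^0_{t_y}\cap(y+F)$ of density at least $e^{-a}$ in a translate of $V_y$.

We contend that the asserted estimate holds for $U'=U\cap F$ whenever $U$ has rank at most $\lambda L^{24}$ and $[V_y:U']\le m$. We may assume $c_F(U')>4m$, for otherwise the sum is empty. Put
\[
\overline U=(U'+V_y)\cap F,\qquad U_1=(\overline U+V_1)\cap F,\qquad U_2=\overline U\cap V_1,
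\]
and write $g_1=g_F(Z,U_1)$ and $g_2=g_{V_1}(Z,U_2)$. Since $U'\subseteq\overline U$ and $|\overline U|\le e^{m+O(D)}|U'|$, Lemma~\ref{lem:chain} yields
\[
g_F(Z,U')\le g_1+g_2+2m\qquad\text{and}\qquad c_F(U_1)+c_{V_1}(U_2)\le(1+\eta)c_F(U')\,.
\]
So every $Z$ counted in $\Sigma_F(U',4m)$ has $g_2>m$ or $g_1>m\ge g_2$.

By the first application of the induction hypothesis, the tests with $g_1>m\ge g_2$ contribute at most $e^{3\eta}\delta c_F(U_1)|w|$. By \eqref{eq:mono} we have $g_1\le g_F(Z,V_1)+O(D)$. So by the second application, the tests with $g_2>m$ contribute at most $e^{3\eta}\delta c_{V_1}(U_2)|w'|$. (There are no such tests if $V_y=V_1$.) Adding the two bounds proves our contention.

Next we merge the fibres. Choose $Y'\subseteq Y$ with $|Y'|\ge L^{-O(1)}|Y|$ on which $t_y$ is constant and $|X_y|$ varies by a factor of at most $e$. The set $X=\bigcup_{y\in Y'}X_y$ has at least $e^{-3s}|W|$ points. So Proposition~\ref{prop:piece}, applied to $(S^0_t)$, gives an outcome $V$ and a translate $x+V$ containing at least $e^{-m/L}|X|$ of them.

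This translate meets at least $e^{-m/L-1}|Y'|$ fibres. On the other hand, it is covered by $e^{[V:F]+O(D)}$ translates of $F$, each of which meets at most $7^D$ fibres. With \eqref{eq:fibres} we obtain $g_W(F,V)\le2m/L$.

Finally, for some $y\in Y'$ the translate contains at least $e^{-m/L}|X_y|$ points of $X_y$, whence $[V_y:V]\le m/L+a$. This implies the bound on $c_F(V\cap F)$. It also shows $[V_y:U\cap F]\le m$ for every $U$ capturing $V$, so that our contention applies.
\end{proof}

A good choice of $F$ lowers the threshold $4m$ back to $m$.

\begin{claim}\label{clm:B}
For every test family satisfying {\upshape(c)} there is an outcome $V$ with $c_W(V)\le3s$ such that every $U$ capturing $V$ satisfies
\[
\Sigma_W(U,m)\le\bigl(\delta+O(L^{-9}/m)\bigr)\,c_W(U)\,|w|\,.
\]
\end{claim}

\begin{proof}
Put $F_0=W_0$ and $P=L^{14}$. For $i<P$ let $F_{i+1}$ be the intersection of $F_i$ with the outcome that Claim~\ref{clm:A} provides for $F_i$. This is legitimate, since each step increases the nullity by at most $r$ and $c_W(F_i)$ by at most $2s+2m/L$. For every test $Z$ we have
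\[
\sum_{i<P}g_{F_i}(Z,F_{i+1})=g_{F_0}(Z,F_P)\le c_{F_0}(F_0\cap Z)\le4s\,,
\]
and each term is at least $-O(D)$. Hence at most $L^5$ terms exceed $m/4$. By averaging we find some $F=F_i$, with outcome $V$, for which the tests with $g_F(Z,V\cap F)>m/4$ have total weight at most $L^{-9}|w|$. Lemma~\ref{lem:chain}(i) shows $c_W(V)\le3s$.

Let $U$ capture $V$. We may assume $c_W(U)>m$. By \eqref{eq:mono} we have $g_W(F,U)\le2m/3$. So Lemma~\ref{lem:chain} gives $g_W(Z,U)\le g_F(Z,U\cap F)+m$ and $c_F(U\cap F)\le(1+\eta)c_W(U)$. Therefore
\[
\Sigma_W(U,5m)\le e^\eta\,\Sigma_F(U\cap F,4m)\le(1+O(\eta))\,\delta\,c_W(U)\,|w|\,.
\]
Furthermore, \eqref{eq:mono} and Lemma~\ref{lem:chain}(iii) imply
\[
g_W(Z,U)\le g_W(Z,V)+m/2+O(D)\le g_F(Z,V\cap F)+3m/4\,.
\]
Thus the tests with $m<g_W(Z,U)\le5m$ contribute at most
\[
e^{5\eta}L^{-9}|w|\le2L^{-9}c_W(U)|w|/m\,.
\]
As $\eta\delta\le L^{-9}/m$, the claim follows.
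\end{proof}

It remains to restore the bound $c_W(V)\le s$. We may assume $|w|=1$, adding the test $W$ if all weights vanish. Put $N=\lfloor e^{L/2}\rfloor$. We construct outcomes $V^1,\dots,V^N$ in turn. To get $V^j$, we apply Claim~\ref{clm:B} to the given family together with the new tests $V^1,\dots,V^{j-1}$, each of weight $\eta/N$.

Take $U=V^j$ in that claim. For $i<j$ it shows that $g=g_W(V^i,V^j)$ satisfies $g\le m$ or $e^{\theta g}\le N/\eta$. In both cases $g\le L^3m$, and so
\[
|V^i+V^j|\ge e^{-L^3m-O(D)}|W|\,.
\]

Some $k+1$ of these outcomes occur at the same time $t'$. The corresponding dense subsets of their translates lie in $S_{t'}\cap(x_0+2\Lambda)$, so all their points are congruent modulo $2\Lambda$. Apply Lemma~\ref{lem:turan}(ii) to them, joining two points if their midpoint is in $S_{t'+1}$. This gives a pair $i<j$. By \eqref{eq:inter}, each midpoint arises from at most $e^{O(D)}|V^i\cap V^j|$ edges between the two sets. So we obtain a set $X\subseteq S_{t'+1}$ with $|X|\ge e^{-3a}|V^i+V^j|$ such that $2\cdot X$ lies in a translate of $V^i+V^j$.

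Proposition~\ref{prop:piece} now gives a piece $V$ with $[X:V]\le m/L$ at a time in $[t+T,t+T+\Delta_\ell]$. It satisfies $c_W(V)\le2L^3m\le s$. Moreover, Lemma~\ref{lem:rules} yields
\[
[V^j:V]\le[V^i+V^j:V]+O(D)\le[2\cdot X:V]+3a+O(D)\le m/2\,.
\]
So every $U\supseteq V$ as in the proposition captures $V^j$, and
\[
\Sigma_W(U,m)\le(1+\eta)\bigl(\delta+O(L^{-9}/m)\bigr)c_W(U)\le\delta_\ell\,c_W(U)\,.\qedhere
\]
\end{proof}

\section{The order of \texorpdfstring{$2$}{2}}\label{sec:order}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\le1$, that $k$ is large in terms of $\eps$, and that $|A|\ge2k$. Fix an integer $u\ge2$ with $u/(u-1)<1+\eps$, and put
\[
\sigma=L^{617},\qquad J=L^{650},\qquad R=\exp(J^{u+2})\,.
\]

By Lemma~\ref{lem:turan}(i), at least $|A|^2/2k$ pairs from $A$ have their sum in $A$, whence $E(A,A)\ge|A|^3/4k^2$. Theorem~\ref{thm:San} gives a proper coset progression $M=H+\psi(W)$ and a point $x$ with
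\begin{equation}\label{eq:start}
|A\cap(x+M)|\ge e^{-L^7}\max\{|A|,|M|\}\,.
\end{equation}
Here $W=\prod_{i\le d}[-N_i,N_i]\subseteq\ZZ^d$ and $d=O(L^6)$. Let $Q$ be the image of $M$ in $\FF_p^n/H$; it is a proper progression of rank $d$. Call the $i$-th generator of $Q$ \emph{long} if $N_i\ge R$, and let $G$ be the subspace spanned by the long generators.

The progression $Q$ is covered by $(3R)^d$ cosets of $G$. So if $|Q\cap G|\ge R^{-2d}|G|$, then by \eqref{eq:start} the preimage of a suitable coset of $G$ is the desired affine subspace. From now on we assume $|Q\cap G|<R^{-2d}|G|$, and we shall derive $\ord_p(2)\le k^{1+\eps}$.

As there is a long generator, we have $p>R$ and $|W|\ge R$. Choose a basis of $G$ among the long generators, and let $0=G_0\subset G_1\subset\dots\subset G_j=G$ be the associated flag. The image $Q_i$ of $Q\cap G_i$ in $G_i/G_{i-1}\cong\FF_p$ is a progression of rank at most $d$ with at least $R$ elements. Adding representatives of these images, we see
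\[
\prod_{i\le j}|Q_i|\le(2d+1)^d|Q\cap G|\le R^{-d}p^j.
\]
So one of them, which we call $Q_\star$, satisfies $R\le|Q_\star|\le p/R$.

For $\xi\in\FF_p$ let $\|\xi\|$ be the logarithm of the least number of translates of $Q$ that cover $\xi\cdot Q$. Then $\|\xi\xi'\|\le\|\xi\|+\|\xi'\|$ and $\|2\|=O(d)$. For $\xi\ne0$, Lemma~\ref{lem:rules}(ii) shows that both $\|\xi\|$ and $\|\xi^{-1}\|$ equal $\log(|Q|/|Q\cap\xi\cdot Q|)+O(d)$. Intersecting a covering with $G_i$ and using \eqref{eq:cover}, we also get
\begin{equation}\label{eq:section}
|Q_\star+\xi\cdot Q_\star|\le e^{\|\xi\|+O(d)}|Q_\star|\,.
\end{equation}

\begin{claim}\label{clm:colour}
The integers in $[1,2^L]$ can be divided into $k$ classes such that $\|2^{T-T'}\|\le\sigma$ whenever $T$ and $T'$ are in the same class.
\end{claim}

\begin{proof}
For every $h\in H$ the sets
\[
S^h_t=\{\gamma\in W\colon2^t(x+h+\psi(\gamma))\in A\}
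\]
form a system on $W$. Indeed, $k+1$ points of $S^h_t$ give distinct elements of $A$, and two of these have their sum in $A$. If the two points are congruent modulo $2\ZZ^d$, this says that their midpoint lies in $S^h_{t+1}$.

By \eqref{eq:start}, at least $e^{-a}|H|$ of these systems satisfy $|S^h_0|\ge e^{-a}|W|$. Theorem~\ref{thm:persist} and the box principle show that for each $T\in[1,2^L]$ there is some $t\in[T,T+L^{609}]$ with
\[
|A\cap2^t\cdot(x+M)|\ge e^{-3s}|M|\,.
\]

Given $k+1$ values of $T$, apply Lemma~\ref{lem:turan}(ii) to these subsets of $A$. For two of the values, $T$ and $T'$, with times $t$ and $t'$, at least $e^{-7s}|M|^2$ pairs have their sum in $A$. Each sum has at most $e^{O(d)}|H|\,|2^t\cdot Q\cap2^{t'}\cdot Q|$ representations, and $|A|\le e^{L^7}|M|$. Therefore $\|2^{\pm(t-t')}\|\le8s$, and
\[
\|2^{\pm(T-T')}\|\le8s+O(dL^{609})\le\sigma/2\,.
\]
Call such numbers $T$, $T'$ close. A maximal set without a close pair has at most $k$ elements, and we assign every other $T$ to one of them that is close to it.
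\end{proof}

Let $\nu=\lceil5d/c_0\rceil=O(L^6)$, where $c_0$ is the constant from Theorem~\ref{thm:Bou}.

\begin{claim}\label{clm:alg}
If $\|\xi\|\le y$ and $\sigma\le y\le J^u$, then $\xi$ is a root modulo $p$ of a nonzero integer polynomial of degree at most $\nu$ whose coefficients have absolute sum at most $\exp(L^{13}y)$.
\end{claim}

\begin{proof}
Put $\ell=\lceil\exp(\nu^2y)\rceil$. Consider the polynomials $f$ of degree at most $\nu$ with coefficients in $\{0,\dots,\ell-1\}$. As $\|\xi^i\|\le iy$, we can divide $Q$ into at most $\ell$ parts such that $\xi^i(z-z')\in2Q$ for all $i\le\nu$ and all $z,z'$ in the same part. For such $z,z'$ we have $f(\xi)(z-z')\in2(\nu+1)\ell Q$. So \eqref{eq:cover} gives $\|f(\xi)\|\le3d\log\ell$. By \eqref{eq:section} and the Cauchy--Schwarz inequality, every nonzero value $b=f(\xi)$ satisfies
\[
E(Q_\star,b\cdot Q_\star)\ge\ell^{-4d}|Q_\star|^3.
\]

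If all these values were distinct, we could apply Theorem~\ref{thm:Bou} to $\ell^\nu\le R$ of them and get $\ell^{c_0\nu}=O(\ell^{4d})$, which is false. So two of our polynomials agree at $\xi$, and their difference is as required.
\end{proof}

\begin{claim}\label{clm:root}
If $\xi\ne0$ satisfies $\|\xi\|\le J^u$ and $\|\xi^J\|\le\sigma$, then the multiplicative order of $\xi$ is at most $2\nu^2$.
\end{claim}

\begin{proof}
Let $f_0$ and $f_1$ be the polynomials that Claim~\ref{clm:alg} provides for $\xi$ with $y=J^u$ and for $\xi^J$ with $y=\sigma$. Their coefficients are smaller than $p$ in absolute value. So $f_1$ is nonconstant, and $f_0$ has a primitive nonconstant irreducible factor $f$ with $f(\xi)\equiv0\pmod p$. Since $\xi\ne0$, we have $f(0)\ne0$.

The resultant of $f(X)$ and $f_1(X^J)$ is divisible by $p$. Its absolute value is at most
\[
\mathcal M(f)^{\nu J}\exp(\nu L^{13}\sigma)\le\exp(\nu L^{13}J^{u+1}+\nu L^{13}\sigma)<p\,,
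\]
so it vanishes. Hence a complex root $\alpha$ of $f$ satisfies $f_1(\alpha^J)=0$. The logarithmic Weil height of $\alpha^J$ is $J$ times that of $\alpha$, and it is at most $\log\mathcal M(f_1)$. Consequently
\[
\log\mathcal M(f)\le\nu L^{13}\sigma/J=O(L^{-14})\,.
\]
Thus $\pm f$ is monic and, by Theorem~\ref{thm:BM}, cyclotomic. As its degree is at most $\nu$, it divides $X^i-1$ for some $i\le2\nu^2$.
\end{proof}

Now put $\tau=\min\{\ord_p(2),2^L\}$. By Claim~\ref{clm:colour}, one of the classes contains a set $B\subseteq[1,\tau]$ with $|B|\ge\tau/k$. Define $B_1=B$ and $B_{i+1}=J\cdot B_i+B$. Let $n_i$ be the number of distinct elements $2^t\in\FF_p$ with $t\in B_i$, so that $n_1=|B|$. For $t,t'\in B_i$ we have
\[
\|2^{t-t'}\|\le\sigma(1+J+\dots+J^{i-1})\le J^i.
\]

Suppose that $i<u$ and $2^{Jt+b}=2^{Jt'+b'}$, where $t,t'\in B_i$ and $b,b'\in B$. Then Claim~\ref{clm:root} applies to $\xi=2^{t-t'}$, which leaves at most $4\nu^4$ possibilities for $\xi$. Hence $n_{i+1}\ge n_i|B|/4\nu^4$. Since $B_u\subseteq[1,J^u\tau]$, we conclude
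\[
\Bigl(\frac{\tau}{4\nu^4k}\Bigr)^u\le n_u\le J^u\tau\,.
\]
Therefore $\tau\le(4\nu^4Jk)^{u/(u-1)}\le k^{1+\eps}<2^L$. This means $\ord_p(2)\le k^{1+\eps}$, contrary to our hypothesis.
\end{proof}

\section{Concluding remarks}

\subsection{The exponent}
We have not determined the true order of the Erd\H{o}s--Moser function. Our constant $c$ in Corollary~\ref{cor:Z} is very small, whereas Ruzsa's construction only shows $c\le1/2$. The powers of $L$ were chosen for convenience. However, the nested restrictions in \S\ref{sec:time} cost several factors of $\log k$, so a different argument seems necessary for reaching $1/2$.

\subsection{Several subspaces}
Theorem~\ref{thm:main} finds one subspace, while Theorem~\ref{thm:TV} covers almost all of $A$. The latter cannot be done with quasi-polynomial bounds, whatever the order of $2$. To see this, let $A\subseteq\FF_p^k$ be the union of the $k$ coordinate hyperplanes and the cube $\{-1,1\}^k$. Two distinct points of the cube have their sum in a coordinate hyperplane, so $\phi(A)\le k+1$. For large $p$, all $k$ hyperplanes must occur among the subgroups in Theorem~\ref{thm:TV}. The one remaining subgroup is proper and hence contains at most half of the cube. Thus $C(k+1)\ge2^{k-1}$.

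\subsection{Other groups}
Theorem~\ref{thm:persist} makes no reference to $\FF_p^n$, and the proof of Claim~\ref{clm:colour} works in every abelian group of odd order. Primality enters through Theorem~\ref{thm:Bou} and the algebra following it. We expect Theorem~\ref{thm:main} to hold, with cosets of subgroups, in all finite abelian groups whose order has only prime factors $p$ satisfying its hypothesis.

\end{document}
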